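\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,textwidth=153mm,textheight=235mm,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\Sel}{\operatorname{Sel}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\rank}{\operatorname{rank}}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{cyr}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{cyr}{"58}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainresult}{Theorem}
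\numberwithin{equation}{section}
\title[Fibers of generic rank]{Fibers of generic rank on split elliptic
surfaces and the Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Consider an elliptic surface over $\PP^1_K$ with a section of prime order
$\ell$, where the number field $K$ contains $\mu_\ell$ and the singular
fibers lie over a nonempty set of rational points. For odd $\ell$ we prove
that the surface satisfies the Tate conjecture if and only if the fibers with
generic Mordell--Weil rank and finite $\ell$-primary Tate--Shafarevich group
are dense in the adelic line. The same holds for $\ell=2$ when multiplicative
fibers of both types occur. The density is therefore unconditional for K3
surfaces of this kind, and for $x^3+y^3=f(T)$ when $f$ is a split polynomial
of any degree and $\mu_3\subset K$. We construct a finite group of torsors
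over $K(T)$ whose specialization contains its own annihilator under the
Cassels--Tate pairing. This bounds the entire primary group, whatever its
exponent.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $K$ be a number field and let $E$ be an elliptic curve over $F=K(T)$
whose minimal elliptic surface $X\to\PP^1$ has at least one singular fiber.
Put $r=\rank E(F)$. Silverman \cite{Si} proved that $\rank E_t(K)\ge r$ for
all but finitely many $t\in K$. Does equality hold infinitely often? This is
conjectured for every nonisotrivial curve over $\Q(T)$ \cite{CP}, and Zywina
\cite{Z1} found the first example. His general theorem \cite{Z2} requires the
sections to account for a first descent, which confines it to surfaces of
geometric genus zero. Savoie \cite{Sa} and Wu and Zhu \cite{WZ} obtain
equality on particular isotrivial K3 surfaces by explicit descents. We prove
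it for a class of surfaces of unbounded geometric genus, with no hypothesis
on any descent.

Call $E$ \emph{split} if all its singular fibers lie over $\PP^1(K)$. Suppose
that $E(F)$ has a point of prime order $\ell$, and let $\phi\colon E\to E'$
be the quotient by this point. We consider two cases.
\begin{itemize}
\item[(M)] There are points $\alpha_+,\alpha_-$ at which $(E,E')$ has Kodaira
types $(\mathrm I_{\ell a},\mathrm I_a)$ and
$(\mathrm I_b,\mathrm I_{\ell b})$ respectively, with $a,b\ge1$.
\item[(C)] We have $E'=E$, and $\phi^2$ is $\ell$ times an automorphism.
\end{itemize}
By the Tate conjecture for $X$ we mean that divisors on $X$ span
$H^2(\overline X,\Q_\ell(1))^{G_K}$. Among the $t\in\PP^1(K)$ with smooth
fiber, put
\[
 \mathcal N=\{t:\ \rank E_t(K)=r\ \text{ and }\
 \Sha(E_t/K)[\ell^\infty]\text{ is finite}\}.
\]

\begin{mainresult}\label{thm:main}
Suppose that $\mu_\ell\subset K$, and that $E$ is split and has a point of
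order $\ell$ over $F$. If $\ell=2$, assume \textup{(M)} or \textup{(C)}. Then
$\mathcal N$ is dense in $\prod_v\PP^1(K_v)$ if and only if the Tate
conjecture holds for $X$.
\end{mainresult}

For odd $\ell$ one of the two cases always holds. For $\ell=2$, case (M)
holds whenever $E$ is nonisotrivial and has no fiber $\mathrm I_n^*$ with
$n\ge1$ (Lemma~\ref{lem:cases}). Some restriction at $\ell=2$ is unavoidable.
The quadratic twists of $X_0(49)$ over $\Q(i)$ form a split rational surface
with $r=0$. They all have root number $-1$, and hence odd $2^\infty$-Selmer
corank \cite{DD1,DD2}.

The known cases of the Tate conjecture give unconditional statements.

\begin{corollary}\label{cor:unconditional}
The set $\mathcal N$ is dense, and in particular infinite, in the following
cases. Here $f\in K[T]$ is any product of linear factors.
\begin{enumerate}
\item The curve $E$ is as in Theorem~\ref{thm:main}, and $X$ is a rational or
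K3 surface.
\item We have $\ell=3$, $\mu_3\subset K$ and $E\colon x^3+y^3=f(T)$, where
$f$ is not a constant times a cube.
\item We have $\ell=2$, $i\in K$ and $E\colon y^2=x^3+f(T)x$, where $f$ is
not a constant times a fourth power.
\end{enumerate}
\end{corollary}

Every surface becomes split over a finite extension. So (1) applies, over all
sufficiently large number fields, to every nonisotrivial elliptic K3 surface
over $\overline\Q$ with a nonzero torsion section and no fiber
$\mathrm I_n^*$, $n\ge1$. Over any number field it applies to
$y^2=x(x-a)(x+b)$ for coprime $a,b\in K[T]$ of degree at most four, provided
that $a$ and $a+b$ are nonconstant and $ab(a+b)$ splits.

Splitting is needed only to produce primes. Over $\Q$ we remove it under
Schinzel's hypothesis in Theorem~\ref{thm:schinzel}. That hypothesis then
gives infinitely many elliptic curves over $\Q$ of rank exactly nine.

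\subsection*{A fixed group that contains its annihilator}
The difficulty in positive geometric genus comes from $\Br(X)$. Its elements
give torsors under $E$ whose fibers are soluble at all primes outside a fixed
finite set, so auxiliary primes cannot remove them from the Selmer group.
Over large fields these torsors have arbitrarily large order. We keep them
and use them to bound everything else.

\begin{mainresult}\label{thm:annihilator}
Let $E$ be as in Theorem~\ref{thm:main} and assume the Tate conjecture for
$X$. For every nonempty open set $\Omega\subset\prod_v\PP^1(K_v)$ there are a
finite group $B\subset H^1(F,E)[\ell^\infty]$ and infinitely many
$t\in\PP^1(K)\cap\Omega$ with the following properties. The rank of $E_t(K)$
is $r$. The group $B$ specializes to a subgroup $B_t$ of
$\Sha(E_t/K)[\ell^\infty]$, whose annihilator there under the Cassels--Tate
pairing satisfies $B_t^\perp\subset B_t$. In particular
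\[
 \#\Sha(E_t/K)[\ell^\infty]\le(\#B)^2 .
\]
\end{mainresult}

To prove the inclusion it is enough to consider the classes in $B_t^\perp$
that a single isogeny carries into the fixed group. We show that these all
come from the generic fiber. Their local conditions and their pairings with
$B_t$ then depend only on congruences on $t$. This is why we never have to
compute a higher descent.

\subsection*{Method and relation to previous work}
The removal of Selmer classes one prime at a time in a pencil comes from
Swinnerton-Dyer's method, as developed in \cite{CSS,Wi}. For twists see Mazur
and Rubin \cite{MR}. That method assumes Condition~(D), which restricts the
Selmer group of the generic fiber. Colliot-Th\'el\`ene and Skorobogatov
\cite{CTS} recently removed Schinzel's hypothesis from the theorem of
\cite{CSS} for split pencils over $\Q$. Our primes come from Kai's number
field version \cite{Kai} of the theorem of Green, Tao and Ziegler. Koymans and
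Pagano \cite{KP} and Zywina \cite{Z2} have applied it to ranks, and
multiplicative fibers of both types are also among the hypotheses of
\cite{Z2}.

Harpaz \cite{Hp} brought the variation of the Cassels--Tate pairing into
Swinnerton-Dyer's method for Kummer varieties. Our starting point is the work
of Wu and Zhu \cite{WZ}. They determine the rank on the Stewart--Top family
over $\Q$ by making the pairing nondegenerate on classes of order three.
Lemma~\ref{lem:criterion} replaces nondegeneracy by a condition that allows
any exponent. Our theorems do not contain theirs, since we require
$\mu_3\subset K$ and do not prescribe the group.

Sections~\ref{sec:local} and~\ref{sec:criterion} give the local conditions
and the finiteness criterion. Section~\ref{sec:fixed} constructs $B$, and
Section~\ref{sec:variation} compares the pairings on different fibers.
Theorems~\ref{thm:annihilator} and~\ref{thm:main} are proved in
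Section~\ref{sec:proofs}. Section~\ref{sec:schinzel} treats surfaces that are
not split.

\section{Preliminaries}\label{sec:prelim}

\subsection{Singular fibers and isogenies}
Let $\Delta$ be the set of points of bad reduction, and put
$U=\PP^1\setminus\Delta$. Until Section~\ref{sec:schinzel} the curve is split,
and we choose $T$ so that $\Delta\subset\OO_K$. The affine line is
geometrically simply connected, so $\#\Delta\ge2$. Let $\widehat\phi$ be the
dual isogeny. We identify both kernels with $\mu_\ell\simeq\Z/\ell\Z$.

Put $M=E[\ell^\infty]$. For $\alpha\in\Delta$ let $I_\alpha$ be the inertia
group of $K((T-\alpha))$. The special fiber of the N\'eron model gives an
exact sequence of $G_K$-modules
\[
 0\longrightarrow M^0_\alpha\longrightarrow M^{I_\alpha}
 \longrightarrow\Phi_\alpha\longrightarrow0,
\]
where $\Phi_\alpha$ is the $\ell$-part of the component group. At an additive
fiber $M_\alpha^0=0$ and $\#\Phi_\alpha\le4$. At a multiplicative fiber
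$M_\alpha^0$ is $\mu_{\ell^\infty}$ and $\Phi_\alpha$ is constant cyclic,
both up to the same quadratic twist. Since $E[\phi]$ is constant, $G_K$ acts
on $\Phi_\alpha$ through a group of order at most two in either case. Objects
attached to $(E',\widehat\phi)$ carry a dash. As $\phi$ maps $M^0_\alpha$
onto $M'^0_\alpha$, the kernel of $\Phi_\alpha\to\Phi'_\alpha$ is the image
of $E[\phi]$.

\begin{lemma}\label{lem:cases}
If $E$ is nonisotrivial and has no fiber $\mathrm I_n^*$ with $n\ge1$, then
\textup{(M)} holds. If $\ell$ is odd, then \textup{(M)} or \textup{(C)} holds.
\end{lemma}

\begin{proof}
For nonisotrivial $E$ the map $\PP^1\to X_0(\ell)$ defined by $\phi$ is
surjective. The fibers over the two cusps have the required types unless they
are $\mathrm I_n^*$. Now let $\ell$ be odd. At an additive fiber $E[\phi]$
embeds in $\Phi_\alpha$, so $\ell=3$ and the type is $\mathrm{IV}$ or
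$\mathrm{IV}^*$. This settles the nonisotrivial case. If $E$ is isotrivial,
such a fiber exists, so $j=0$ and inertia acts through
$\mu_3\subset\operatorname{Aut}(E)$. It fixes $E[\phi]$, which is therefore
$E[\sqrt{-3}]$.
\end{proof}

In case (C) all singular fibers are additive. We choose any
$\alpha_+=\alpha_-\in\Delta$. Here $\widehat\phi$ is $\phi$ times an
automorphism, and we identify the dashed objects with the others. In both
cases $E[\phi]$ embeds in $\Phi_{\alpha_+}$. In case (M) the Tate
parametrization also gives
\begin{equation}\label{eq:mult}
 \phi(M^{I_{\alpha_+}})=M'^{\,I_{\alpha_+}},\qquad
 E[\phi]\subset M^0_{\alpha_-}.
\end{equation}
Every construction and statement below for $(E,\phi,\alpha_+,\alpha_-)$ has a
counterpart for $(E',\widehat\phi,\alpha_-,\alpha_+)$, which we use without
restating it.

Let $k_\alpha$ be the abelian extension of $K$ cut out by
$\Phi_\alpha\oplus\Phi'_\alpha$. The fields $k_\pm=k_{\alpha_\pm}$ have degree
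at most two. Put $\sigma_{\alpha_\pm}=1$. For every other $\alpha$ choose
$\sigma_\alpha\in G_K$ generating the image of $G_K$ in
$\operatorname{Aut}\Phi_\alpha$ and also its image in
$\operatorname{Aut}\Phi'_\alpha$. This is possible because a group is not the
union of two proper subgroups.

\subsection{Selmer groups and the pairing}
Let $\iota$ denote the map
$L^\times/L^{\times\ell}=H^1(L,E[\phi])\to H^1(L,M)$, for the generic fiber or
any smooth fiber over a field $L$. Its image is the kernel of $\phi$. Put
\[
 \mathcal H=H^1(U,M)\big/\bigl(E(F)\otimes\Q_\ell/\Z_\ell\bigr)
 =H^1(U,E)[\ell^\infty],
\]
and let $H\subset\mathcal H$ consist of the classes trivial on every
$I_\alpha$. A class $\eta\in H^1(F,M)$ trivial on $I_\alpha$ restricts to an
element of $H^1(K,M^{I_\alpha})$, with image
$\partial_\alpha\eta\in H^1(K,\Phi_\alpha)$. This defines $\partial_\alpha$ on
$H$. For $\sigma\in G_K$ the value $\partial_\alpha\eta(\sigma)$ is taken in
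$\Phi_\alpha/(\sigma-1)\Phi_\alpha$.

Write $Y_\eta\to U$ for the torsor of $\eta\in\mathcal H$. We call $\eta$
\emph{soluble at} $t\in U(K_v)$ if its fiber at $t$ has a $K_v$-point. This
condition is open and closed in $t$, as $Y_\eta\to U$ is smooth and proper.
For finite $v\nmid\ell$ it means that $\eta_t=0$ in $H^1(K_v,M_t)$. For
$t\in U(K)$ let
\[
 \Gamma_t=\Sel_{\ell^\infty}(E_t/K)\big/
 \operatorname{im}\bigl(E(F)\otimes\Q_\ell/\Z_\ell\bigr).
\]
A class of $\mathcal H$ soluble at $t$ over every $K_v$ specializes to
$\eta_t\in\Gamma_t$. The Cassels--Tate pairing pulls back to $\Gamma_t$ and
$\Gamma'_t$, and $\phi,\widehat\phi$ are adjoint for it.

Let $Y$ be a torsor under an elliptic curve $J$ over a field $L$. We say that
$A\in\Br(Y)$ \emph{represents} $\eta\in H^1(L,J)$ if they have the same image
in $H^1(L,\Pic\overline Y)$. For $L=K$ and $P,P'\in Y(K_v)$, the local Tate
pairing is then given by \cite{Li}
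\begin{equation}\label{eq:tate}
 \langle\eta,P-P'\rangle_v=\inv_vA(P)-\inv_vA(P').
\end{equation}
If $[Y]$ and $\eta$ lie in $\Sha(J/K)$, then for any local points $P_v$
\cite[Chap.~I, Sec.~6]{Mi}
\begin{equation}\label{eq:ct}
 \langle[Y],\eta\rangle=\sum_v\inv_vA(P_v).
\end{equation}
Both formulas hold up to universal signs, which play no role.

\subsection{Prime values and Frobenius conditions}\label{sec:primes}
For $z=(\lambda,\mu)$ put $t=\lambda/\mu$ and $l_\alpha(z)=\lambda-\alpha\mu$.
A neighborhood in $K_v^2$ for archimedean $v$ is always taken to be stable
under positive real scalars. We use the following theorem of Kai
\cite[Sec.~13, especially Proposition~13.2]{Kai}. Let $S$ be a finite set of
places containing the archimedean ones, and for $v\in S$ let
$\Omega_v\subset K_v^2$ be a neighborhood of some point. Then there is
$z\in\OO_S^2$, lying in every $\Omega_v$, for which the $l_\alpha(z)$ generate
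distinct prime ideals of $\OO_S$. The statement quoted in \cite[Sec.~2]{Z2}
records only the ratio $t$ at infinity. Signs can be prescribed as well,
because Kai's asymptotic formula counts solutions in arbitrary convex bodies.

A \emph{datum} $D=(S,(z_v)_v)$ consists of such a set $S$ and of pairs
$z_v\in K_v^2$ for all places, subject to two conditions.
\begin{enumerate}
\item The set $S$ contains the places above $\ell$ and those ramified in the
$k_\alpha$. The ring $\OO_S$ is principal, differences of distinct elements of
$\Delta$ are $S$-units, and $E,E'$ extend to abelian schemes on the complement
$\mathcal U_S$ of $\Delta$ in $\PP^1_{\OO_S}$.
\item Each $t_v=\lambda_v/\mu_v$ is transcendental over $K$. For $v\notin S$
we have $z_v\in\OO_v^2$ and all $l_\alpha(z_v)$ are units.
\end{enumerate}
A \emph{prime pair} for $D$ is a $z\in\OO_S^2$ for which the $l_\alpha(z)$
generate distinct primes $\p_\alpha$ of $\OO_S$. A statement holds \emph{for
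$z$ close to $D$} if it holds for all prime pairs that lie in suitable
neighborhoods of $z_v$ at finitely many places. Kai's theorem, applied to a
larger set than $S$, shows that such pairs always exist.

For $z$ close to $D$, the point $t$ and the primes $\p_\alpha$ avoid any given
finite sets. Artin reciprocity for $l_\alpha(z)$ gives an element
$\gamma_\alpha(D)\in G_K^{\rm ab}$ that equals $\Fr_{\p_\alpha}$ in any given
finite abelian extension, for $z$ close to $D$.

To \emph{add a prime $\q\notin S$ at $\alpha$} means to adjoin $\q$ to $S$ and
replace $z_\q$ by a pair with $\mu_\q$ a unit and $v_\q(t_\q-\alpha)=1$. In
abelian extensions unramified at $\q$ this divides $\gamma_\alpha$ by $\Fr_\q$
and leaves the other $\gamma_\beta$ unchanged.

\section{Local conditions on specialized classes}\label{sec:local}

\begin{lemma}\label{lem:local}
Let $\eta\in H^1(F,M)$ and $\alpha\in\Delta$. The following hold for all but
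finitely many $v$, where $t\in K_v$ satisfies $v(t-\alpha)=1$ in
\textup{(1)--(3)}.
\begin{enumerate}
\item The class $\eta_t$ is trivial on the inertia group $I_v$ if and only if
$\eta$ is trivial on $I_\alpha$.
\item The classes in $H^1(K_v,M_t)$ trivial on $I_v$ form the group
$\Phi_\alpha/(\Fr_v-1)\Phi_\alpha$. If $\eta$ is trivial on $I_\alpha$, then
$\eta_t=\partial_\alpha\eta(\Fr_v)$. For a unit $u$, the class $\iota(u)$ is
the image of the value at $\Fr_v$ of the Kummer character of $u$.
\item If $\alpha=\alpha_+$ and $v$ splits in $k_+$, then $\iota$ is injective
on unit classes. In case \textup{(M)}, moreover, $\iota(f)$ is nontrivial on
$I_v$ whenever $\ell\nmid v(f)$.
\item If $\eta\in H^1(U,M)$ and $t\in K_v$ does not reduce to a point of
$\Delta$, then $\eta_t=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $s=T-\alpha$. For large $S$ both $M$ and $\eta$ extend over $\OO_S((s))$.
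The Galois action on $E[\ell]$ is unipotent, so they are trivialized by a
pro-$\ell$ cover. By Abhyankar's lemma they factor through
$\Z_\ell(1)\rtimes G_{K,S}$, where the first factor is the image of
$I_\alpha$ and acts on the roots of $s$. Substituting $t-\alpha$ for $s$ gives
a homomorphism from $G_{K_v}$ to this group, which pulls $M,\eta$ back to
$M_t,\eta_t$. It induces the usual map to $G_{K,S}$. Since $t-\alpha$ is a
uniformizer, it maps $I_v$ onto $\Z_\ell(1)$. This proves (1).

The classes trivial on $I_v$ form $M^{I_\alpha}/(\Fr_v-1)M^{I_\alpha}$. On the
divisible group $M_\alpha^0$ the operator $\Fr_v-1$ is multiplication by a
nonzero integer, which gives (2). Part (3) follows from (2) and
\eqref{eq:mult}. In (4) the curve has good reduction, the class is unramified,
and $\Fr_v-1$ is surjective on $M_t$.
\end{proof}

Kai's theorem controls Frobenius elements in abelian extensions. The elements
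$\sigma_\alpha$ were chosen so that this suffices.

\begin{lemma}\label{lem:abelian}
Let $\eta\in H$ satisfy $\partial_\alpha(\phi\eta)=0$. There is a finite
abelian extension $L/K$ such that, among the $\sigma$ agreeing with
$\sigma_\alpha$ on $k_\alpha$, the value $\partial_\alpha\eta(\sigma)$ depends
only on $\sigma|_L$. If $\alpha=\alpha_+$, the restriction of
$\partial_\alpha\eta$ to $G_{k_+}$ is a homomorphism
$\chi_\eta\colon G_{k_+}\to E[\phi]$.
\end{lemma}

\begin{proof}
If $\alpha\ne\alpha_\pm$, then $\Phi_\alpha/(\sigma-1)\Phi_\alpha$ is the
group of $G_K$-coinvariants, and a cocycle with values in it is a
homomorphism. If $\alpha=\alpha_\pm$, the restriction to $G_{k_\alpha}$ is a
$G_K$-equivariant homomorphism into $\ker(\Phi_\alpha\to\Phi'_\alpha)$. This
kernel is the image of $E[\phi]$, so $G_K$ acts trivially on it. The field cut
out therefore has as Galois group a central extension of the cyclic group
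$\operatorname{Gal}(k_\alpha/K)$, and such a group is abelian.
\end{proof}

\section{A criterion for finiteness of the entire primary group}
\label{sec:criterion}

\begin{lemma}\label{lem:criterion}
Let $B_t\subset\Gamma_t$ and $B'_t\subset\Gamma'_t$ be finite subgroups with
$\phi B_t\subset B'_t$ and $\widehat\phi B'_t\subset B_t$. Put
\[
 Z_t=\{y\in B_t^\perp:\phi y\in B'_t\},\qquad
 Z'_t=\{y\in B_t'^\perp:\widehat\phi y\in B_t\}.
\]
If $Z_t\subset B_t$ and $Z'_t\subset B'_t$, then $B_t^\perp\subset B_t$ and
$\#\Gamma_t\le(\#B_t)^2$.
\end{lemma}

\begin{proof}
By adjointness the two isogenies carry $B_t^\perp$ and $B_t'^\perp$ into each
other. Suppose that $y\in B_t^\perp\setminus B_t$. The sequence
$y,\ \phi y,\ \ell y,\ \phi\ell y,\ldots$ reaches zero, so it has a last term
outside $B_t$ or $B'_t$ respectively. That term lies in $Z_t\setminus B_t$ or
in $Z'_t\setminus B'_t$, a contradiction. Finally $\Gamma_t/B_t^\perp$ embeds
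in the dual of $B_t$.
\end{proof}

\section{Fixed classes on the generic fiber}\label{sec:fixed}
In this section and the next we assume the Tate conjecture for $X$.

\subsection{The finite group}
Let $\mathcal B$ be the group of $\xi\in H$ such that
$\partial_{\alpha_+}\xi$ vanishes on $G_{k_+}$ and $\partial_{\alpha_-}\xi$
vanishes on $G_{k_-}$. The next lemma is our only use of the conjecture.

\begin{lemma}\label{lem:finite}
The groups $\mathcal B$ and $\mathcal B'$ are finite.
\end{lemma}

\begin{proof}
A class in $H$ becomes everywhere locally trivial over $\overline K(T)$. The
Tate--Shafarevich group over that field is $\Br(\overline X)$
\cite[Sec.~4]{Gr}. Its rational Tate module is isomorphic to the orthogonal
complement of the divisor classes in $H^2(\overline X,\Q_\ell(1))$. The Tate
conjecture therefore says that $\Br(\overline X)[\ell^\infty]^{G_K}$ is
finite, and this property passes to $E'$ by isogeny.

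It remains to bound the classes $\xi\in\mathcal B$ coming from
$H^1(K,E(\overline K(T)))$. Choose a finite Galois extension $K_1\supset k_+k_-$
over which the finitely generated group $E(\overline K(T))$ is defined. On
$G_{K_1}$ the class $\xi$ is a homomorphism into the kernel of
\[
 E(\overline K(T))[\ell^\infty]\longrightarrow
 \Phi_{\alpha_+}\times\Phi_{\alpha_-}.
\]
This kernel is zero. In case (C) the fiber is additive. In case (M) a nonzero
subgroup of $M^0_{\alpha_-}$ contains $E[\phi]$, which embeds in
$\Phi_{\alpha_+}$. Hence $\xi$ comes from the finite group
$H^1(\operatorname{Gal}(K_1/K),E(\overline K(T)))$.
\end{proof}

Fix the open set $\Omega$ of Theorem~\ref{thm:annihilator}.

\begin{proposition}\label{prop:fixed}
There is a datum $D_0=(S_0,(z_v))$ such that $\gamma_\alpha(D_0)$ agrees with
$\sigma_\alpha$ on $k_\alpha$ for every $\alpha$, and such that closeness to
$t_v$ at the places of $S_0$ implies $t\in\Omega$. It can be chosen so that the
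group
\[
 B=\{\xi\in\mathcal B:\xi\text{ is soluble at }t_v\text{ for all }v\in S_0\}
\]
and its counterpart $B'$ have the following properties.
\begin{enumerate}
\item Every $\xi\in B$ has $\partial_\alpha\xi=0$ for all $\alpha$. For
$v\notin S_0$ it is soluble at every $t\in K_v$ with $v(t-\alpha)\le1$ for all
$\alpha$.
\item Every $\xi\in B'$ equals $\phi\widetilde\xi$ for a class
$\widetilde\xi$ coming from $H^1(\mathcal U_{S_0},M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start from a datum adapted to $\Omega$, with $S$ so large that
Lemma~\ref{lem:local} applies outside $S$ to all classes in $\mathcal B$ and
$\mathcal B'$. Suppose that one of them has $\partial_\alpha\xi\ne0$. Then
$\partial_\alpha\xi(\sigma)\ne0$ for some $\sigma$. Indeed, a class vanishing
at every $\sigma$ is inflated from the cyclic group through which $G_K$ acts,
and vanishes at a generator of that group. By the Chebotarev theorem and
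Lemma~\ref{lem:local}(2), we can add a prime at $\alpha$ where $\xi$ is not
soluble. Do this for all such classes. Then add one more prime at each
$\alpha$ to give $\gamma_\alpha$ the required value on $k_\alpha$. Now (1)
follows from Lemma~\ref{lem:local}.

The obstruction to lifting $\xi\in B'$ to $H^1(U,M)$ is a class
$o\in H^2(U,\mu_\ell)$. This group embeds in $\Br(U)$, because $\Pic U=0$. The
value $o(t)$ vanishes wherever $\xi$ is soluble, since $\phi$ maps
$E_t(K_v)\otimes\Q_\ell/\Z_\ell$ onto $E'_t(K_v)\otimes\Q_\ell/\Z_\ell$. For
almost all $v$ and $v(t-\alpha)=1$, the invariant of $o(t)$ is the value at
$\Fr_v$ of the residue of $o$ at $\alpha$. By (1) all residues vanish, so
$o\in\Br(K)$. It vanishes at every $t_v$ and is therefore zero. Choose the
lifts and enlarge $S$, keeping the $z_v$, until they extend over
$\mathcal U_S$. By (1) this does not change $B$ or $B'$.
\end{proof}

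We fix $B$, $B'$ and the lifts from now on. By their definition
$\phi B\subset B'$ and $\widehat\phi B'\subset B$.

\subsection{Two auxiliary primes}
A product $\prod l_\alpha(z)^{e_\alpha}$ is a function of $t$ modulo $\ell$th
powers only when $\ell$ divides $\sum e_\alpha$. We now exclude the other
products from the descent.

Choose a large prime $\q_+\notin S_0$ that splits completely in a sufficiently
large finite Galois extension. We can arrange the following properties.
\begin{enumerate}
\item[(a)] The prime splits in every $k_\alpha$. Both $-1$ and the differences
of distinct elements of $\Delta$ are $\ell$th powers at $\q_+$.
\item[(b)] We have $\q_+=x_+\OO_K$, where $x_+$ is an $\ell$th power at every
place of $S_0$.
\item[(c)] If $t-\alpha_+$ is $x_+$ times the $\ell$th power of a unit of
$K_{\q_+}$, then over this field $\ker\iota\subset\langle x_+\rangle$, and
$\widetilde\xi_t\in\iota(\langle x_+\rangle)$ for all $\xi\in B'$.
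\end{enumerate}
Property (b) is splitting in a ray class field. For (c) put $s=T-\alpha_+$.
Since $\phi\widetilde\xi$ is trivial on $I_{\alpha_+}$, so is
$\widetilde\xi-\iota(s^j)$ for some $j$. We make its image under
$\partial_{\alpha_+}$ vanish at $\Fr_{\q_+}$. Then
$\widetilde\xi_t=\iota(x_+^j)$ by Lemma~\ref{lem:local}(2). In case (M) the
map $\iota$ is injective by Lemma~\ref{lem:local}(3). In case (C) the fiber is
additive, so $H^1(I_{\alpha_+},M)=0$, and the same argument for $\iota(s)$
gives $\iota(x_+)=0$. The kernel is then $\langle x_+\rangle$ by
Lemma~\ref{lem:local}(3).

Add $\q_+$ at $\alpha_+$, with $t_{\q_+}$ as in (c) and with $\mu_{\q_+}$ not
an $\ell$th power. In case (C) put $\q_-=\q_+$ and $x_-=x_+$. In case (M) add
$\q_-=x_-\OO_K$ at $\alpha_-$ by the same construction for $E'$. Here we use
$S_0\cup\{\q_+\}$ in (b), and we also require $x_+$ to be an $\ell$th power at
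$\q_-$. Put
\[
 N_\pm=k_\pm\bigl(x_+^{1/\ell},x_-^{1/\ell}\bigr).
\]
A datum is \emph{admissible} if it arises from the one just constructed by
adding finitely many primes at $\alpha_+$ that split completely in $N_+$, and
finitely many at $\alpha_-$ that split completely in $N_-$.

Let $D=(S,(z_v))$ be admissible and let $z$ be close to $D$. Then
$\Fr_{\p_\alpha}$ agrees with $\sigma_\alpha$ on $k_\alpha$. By
Proposition~\ref{prop:fixed}(1), the groups $B,B'$ specialize to subgroups
$B_t\subset\Gamma_t$ and $B'_t\subset\Gamma'_t$. Write Hilbert symbols of
order $\ell$ additively. For $u\in\OO_S^\times$ and $\alpha\in\Delta$ we have
\begin{equation}\label{eq:symbols}
 (x_\pm,u)_{\q_\pm}=0,\qquad
 (x_\pm,l_\alpha(z))_{\q_\pm}=(x_\pm,\mu)_{\q_\pm}\ne0 .
\end{equation}
The first identity is Hilbert reciprocity, since $x_\pm$ is an $\ell$th power
at the other places of $S$. The second follows from $l_\alpha(z)=\mu(t-\alpha)$
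and (a). Reciprocity applied to the second shows that $x_\pm$ is not an
$\ell$th power at any $\p_\alpha$.

Consider the finite subset of $\mathcal H$ consisting of the classes
\begin{equation}\label{eq:classes}
 \widetilde\xi+\iota\Bigl(u\prod_{\alpha}(T-\alpha)^{e_\alpha}\Bigr),
 \qquad \xi\in B',\quad u\in\OO_S^\times,\quad\sum_\alpha e_\alpha=0 .
\end{equation}
Let $\mathcal G_S$ be its intersection with $H$. Thus
$\phi\mathcal G_S\subset B'$.

\begin{proposition}\label{prop:geometric}
For $z$ close to an admissible datum, every $y\in\Gamma_t$ with
$\phi y\in B'_t$ equals $\eta_t$ for some $\eta\in\mathcal G_S$.
\end{proposition}

\begin{proof}
Write $\phi y=\xi_t$. Since $\phi$ maps $E(F)\otimes\Q_\ell/\Z_\ell$ onto its
counterpart, $y$ is represented by a Selmer class $\widetilde\xi_t+\iota(f)$
with $f\in K^\times$. Outside $S$ and the $\p_\alpha$, the module $M_t$ and the
classes $y,\widetilde\xi_t$ are unramified, so $\ell\mid v(f)$. As $\OO_S$ is
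principal, we may take $f=u\prod l_\alpha(z)^{e_\alpha}$ with
$u\in\OO_S^\times$.

The Selmer class vanishes at $\q_+$. By (c), $f$ is locally a power of $x_+$
modulo $\ell$th powers, so $(x_+,f)_{\q_+}=0$. Now \eqref{eq:symbols} gives
$\ell\mid\sum e_\alpha$, and we may assume that the sum is zero. Hence
$y=\eta_t$ with $\eta$ of the form \eqref{eq:classes}. The $\p_\alpha$ avoid the
exceptional primes of this finite set of classes. Solubility at $\p_\alpha$
and Lemma~\ref{lem:local}(1) therefore give $\eta\in H$.
\end{proof}

\section{Brauer classes and variation of the Cassels--Tate pairing}
\label{sec:variation}

\subsection{The governing Brauer class}
Let $\xi\in B$. Since $\xi\in H$, the torsor $Y_\xi$ extends over $\PP^1$ to a
torsor under the N\'eron model. Since $\partial_\alpha\xi=0$, its fiber at
$\alpha$ has a geometrically irreducible component defined over $K$. Delete
the other components, and keep the name $Y_\xi$ for the result. It is smooth
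over $\PP^1$ with geometrically integral fibers. Let $\mathcal Y_\xi$ be its
pullback to the punctured plane with coordinates $z=(\lambda,\mu)$.

\begin{lemma}\label{lem:brauer}
For $\xi\in B$ and $\eta\in H$ there is $A_{\xi,\eta}\in\Br(\mathcal Y_\xi)$
that represents $\eta_t$ on the fiber at $z\in K^2$, for all but finitely many
values of $t$.
\end{lemma}

\begin{proof}
We have $H^3(K(T),\mathbf G_m)=0$ \cite[p.~241]{Ha}. By the Hochschild--Serre
sequence, some Brauer class $A$ on the generic fiber of $Y_\xi$ represents
$\eta$. By spreading out, it represents $\eta_t$ for all but finitely many $t$.

Let $P$ be a closed point of $\PP^1$. Over the fraction field of the strict
henselization at $P$, the class $\eta$ vanishes and the Brauer group of the
field is zero. Hence $A$ vanishes there. Its residue along the fiber at $P$
therefore dies over $\overline K$. The fiber is geometrically integral, so the
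residue is a constant character $\psi_P\in H^1(K(P),\Q/\Z)$. Let $l_P$ be a
linear form in $z$ over $K(P)$ that vanishes at $P$. The class
\[
 A_{\xi,\eta}=A-\sum_P\operatorname{Cor}_{K(P)/K}(\psi_P,l_P)
\]
has no residues on $\mathcal Y_\xi$, and lies in $\Br(\mathcal Y_\xi)$ by
purity. The sum is finite and constant on fibers, so it does not change the
class represented.
\end{proof}

Let $\eta\in H'$ with $\xi=\widehat\phi\eta\in B$. The isogeny induces a
$\mu_\ell$-torsor $Y_\eta\to Y_\xi$ over $U$. Write
$c_\eta(P)\in K_v^\times/K_v^{\times\ell}$ for the class of its fiber at a
local point $P$. Near each point of the irreducible fiber at $\alpha_+$, this
torsor is given by the $\ell$th root of a unit times $(T-\alpha_+)^{m_\eta}$,
for a single exponent $m_\eta\in\Z/\ell\Z$.

Fix an admissible datum $D=(S,(z_v))$. Let $L$ be a finite abelian extension
that contains the $k_\alpha$ and serves in Lemma~\ref{lem:abelian} for all
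classes in $\mathcal G_S$ and $\mathcal G'_S$. Choose a finite set
$S^*\supset S$ and models of the $\mathcal Y_\xi$ over $\OO_{S^*}$ so that the
following statements and their counterparts hold for $v\notin S^*$.
\begin{itemize}
\item The field $L$ is unramified at $v$, and Lemma~\ref{lem:local} applies to
all classes in $\mathcal G_S$.
\item Each $\mathcal Y_\xi$ has an $\OO_v$-point above every primitive
$z\in\OO_v^2$, and the $A_{\xi,\eta}$ with $\eta\in\mathcal G_S$ vanish at all
$\OO_v$-points.
\item If $\eta\in\mathcal G'_S$ and $P$ is an $\OO_v$-point of
$\mathcal Y_{\widehat\phi\eta}$ with $v(t-\alpha_+)=1$, then
$v(c_\eta(P))=m_\eta$.
\end{itemize}
These follow by spreading out, together with the Lang--Weil estimate and
Hensel's lemma for the existence of points.

Next choose neighborhoods $\Omega_v$ of $z_v$, for $v\in S^*$, that avoid the
exceptional values in Lemma~\ref{lem:brauer} and on which the solubility of
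each class in $B$, $B'$, $\mathcal G_S$ and $\mathcal G'_S$ is constant. Let
$z\in K^2$ lie in all $\Omega_v$. If $\xi\in B$, and $\eta\in\mathcal G_S$ is
soluble at the places of $S^*$, put
\begin{equation}\label{eq:lambda}
 \Lambda(\xi,\eta)=\sum_{v\in S^*}\inv_vA_{\xi,\eta}(P_v),
\end{equation}
where the $P_v$ are local points above $z$. By \eqref{eq:tate} the choice of
points is irrelevant. After shrinking the $\Omega_v$, so is the choice of $z$.
Indeed, a point above $z_v$ deforms to nearby fibers with the same invariant,
and positive scaling at an archimedean place moves it along a path. If $z$ is
primitive outside $S^*$ and $\eta$ is everywhere soluble at $t$, integral
points at the remaining places in \eqref{eq:ct} give
\begin{equation}\label{eq:constant}
 \langle\xi_t,\eta_t\rangle=\Lambda(\xi,\eta).
\end{equation}

Let $Z(D)$ be the set of $\eta\in\mathcal G_S$ satisfying three conditions.
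\begin{enumerate}
\item[(Z1)] The class $\eta$ is soluble at $t_v$ for all $v\in S^*$.
\item[(Z2)] We have $\partial_\alpha\eta(\gamma_\alpha(D))=0$ for all
$\alpha\in\Delta$.
\item[(Z3)] We have $\Lambda(\xi,\eta)=0$ for all $\xi\in B$.
\end{enumerate}
Condition (Z2) is meaningful by Lemma~\ref{lem:abelian}. For $z$ close to $D$,
Lemma~\ref{lem:local} and \eqref{eq:constant} show that $\eta\in Z(D)$ exactly
when $\eta_t$ lies in $B_t^\perp\subset\Gamma_t$. So $Z(D)$ is independent of
the choices. By Proposition~\ref{prop:geometric},
\begin{equation}\label{eq:Z}
 Z_t=\{\eta_t:\eta\in Z(D)\}\qquad\text{for $z$ close to $D$.}
\end{equation}

\subsection{The comparison after adding a prime}

\begin{lemma}\label{lem:detect}
If $\eta\in Z(D)\setminus B$, then $\chi_\eta$ is nonzero on $G_{N_+}$.
\end{lemma}

\begin{proof}
Otherwise $\chi_\eta$ is the Kummer character of some
$x\in\langle x_+,x_-\rangle$, and $\partial_{\alpha_+}(\eta-\iota(x))$ vanishes
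on $G_{k_+}$. In case (M), the map $\phi$ is injective on $\Phi_{\alpha_-}$ and
$\phi\eta\in B'$, so $\partial_{\alpha_-}(\eta-\iota(x))$ vanishes on
$G_{k_-}$. In both cases $\eta-\iota(x)\in\mathcal B$. Since $x$ is an
$\ell$th power at the places of $S_0$, this class lies in $B$.

It follows that $\iota(x)$ is everywhere soluble for $z$ close to $D$. In case
(M), Lemma~\ref{lem:local}(3) at $\q_+$ shows that $x$ is a power of $x_-$
modulo $\ell$th powers. In case (C) this is automatic. But $x_-$ is a unit and
not an $\ell$th power at $\p_{\alpha_+}$. Lemma~\ref{lem:local}(3) at that
prime shows that $x$ is an $\ell$th power. Thus $\eta\in B$.
\end{proof}

\begin{proposition}\label{prop:reduce}
Let $D$ be admissible and let $\eta_0\in Z(D)\setminus B$. There is an
admissible datum $D_1$ with
\[
 Z(D_1)\subset Z(D)\setminus\{\eta_0\},\qquad Z'(D_1)\subset Z'(D).
\]
\end{proposition}

\begin{proof}
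Put $\chi=\chi_{\eta_0}$. By Lemma~\ref{lem:detect} there is a prime
$\q\notin S^*$ that splits completely in $N_+$ and has $\chi(\Fr_\q)\ne0$. Add
it at $\alpha_+$ to obtain $D_1$. Let $z$ be close to $D_1$, so that it lies in
the neighborhoods $\Omega_v$ chosen for $D$. Write $\p=\p_{\alpha_+}$. In $L$
we have
\[
 \Fr_\q\Fr_\p=\gamma_{\alpha_+}(D),\qquad
 \Fr_{\p_\alpha}=\gamma_\alpha(D)\quad(\alpha\ne\alpha_+).
\]
Both $\q$ and $\p$ split in $k_+$. By Lemma~\ref{lem:local}, a class $\eta$ in
$\mathcal G_S$ or $\mathcal G'_S$ is everywhere soluble at $t$ exactly when it
satisfies (Z1), (Z2) and $\partial_{\alpha_+}\eta(\Fr_\q)=0$. With
\eqref{eq:constant} this gives
\[
 Z(D_1)\cap\mathcal G_S\subset Z(D)\setminus\{\eta_0\},\qquad
 Z'(D_1)\cap\mathcal G'_S\subset Z'(D).
\]
We also see that $\eta_0$ is soluble at $t$ away from $\q$ and $\p$, and that
\begin{equation}\label{eq:opposite}
 \chi(\Fr_\p)=-\chi(\Fr_\q).
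\end{equation}

It remains to show that no new classes appear. Let $w$ generate $\q\OO_S$. Any
$\eta_1\in Z'(D_1)$ has the form $\eta+\iota'(w^e)$ with
$\eta\in\mathcal G'_S$. We prove that $\ell\mid e$. Put
$\xi=\widehat\phi\eta=\widehat\phi\eta_1\in B$ and $A=A_{\xi,\eta_0}$.

The cover $Y_{\eta_1}\to Y_\xi$ is the twist of $Y_\eta\to Y_\xi$ by the
constant class $w^e$. Choose local points on $Y_{\eta_1,t}$ at all places, and
let $P_v$ be their images on $Y_{\xi,t}$. Then $c_\eta(P_v)=w^{e'}$ for every
$v$, where $e'=\pm e$ according to the convention for twists. The pullback of
$A$ to $Y_{\eta_1,t}$ represents $(\phi\eta_0)_t$, because pullback by
$\widehat\phi$ induces $\phi$ on $\Pic^0$. Since $\phi\eta_0\in B'$ and
$\eta_1\in Z'(D_1)$, formula \eqref{eq:ct} gives
\begin{equation}\label{eq:sum}
 \sum_v\inv_vA(P_v)=0 .
\end{equation}

The places of $S^*$ contribute $\Lambda(\xi,\eta_0)$, which is zero by (Z3).
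For $v\notin S^*$ choose an integral point $P_v^0$ above $z$. By
\eqref{eq:tate}, the term at $v$ is $\langle\eta_{0,t},P_v-P_v^0\rangle_v$. It
vanishes unless $v$ is $\q$ or $\p$. At these two primes $\eta_{0,t}$ is the
image of the unramified character $\Fr_v\mapsto\chi(\Fr_v)$ with values in
$E[\phi]$. The Tate pairing is the cup product of this character with the
$\widehat\phi$-Kummer class of $P_v-P_v^0$, which is
$c_\eta(P_v)/c_\eta(P_v^0)$. Up to a normalization independent of $v$, the term
is therefore
\[
 \chi(\Fr_v)\,\bigl(e'\,v(w)-m_\eta\bigr).
\]
By \eqref{eq:opposite} the two terms involving $m_\eta$ cancel. Thus
\eqref{eq:sum} becomes $e'\chi(\Fr_\q)=0$. Hence $\ell\mid e$ and
$Z'(D_1)\subset\mathcal G'_S$.

In case (C) we have $Z(D_1)=Z'(D_1)$, and the proof is complete. In case (M),
write an element of $Z(D_1)$ as $\eta+\iota(w^e)$ with $\eta\in\mathcal G_S$.
Its specialization and $\eta_t$ are both trivial on $I_\q$. So $\ell\mid e$ by
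Lemma~\ref{lem:local}(3), and $Z(D_1)\subset\mathcal G_S$.
\end{proof}

\section{Fibers of generic rank}\label{sec:proofs}

\subsection{Proof of the annihilator theorem}
\begin{proof}[Proof of Theorem~\ref{thm:annihilator}]
Choose an admissible datum $D$ that minimizes $\#Z(D)+\#Z'(D)$.
Proposition~\ref{prop:reduce} and its counterpart give $Z(D)\subset B$ and
$Z'(D)\subset B'$. Let $z$ be close to $D$, so that $t\in\Omega$. By
\eqref{eq:Z} and Lemma~\ref{lem:criterion}, we have $B_t^\perp\subset B_t$ and
$\#\Gamma_t\le(\#B)^2$. In particular the $\ell^\infty$-Selmer group has corank
at most $r$.

We can make $t$ avoid any finite set. This gives infinitely many $t$, and by
\cite[Theorem~C]{Si} we may assume that $E(F)$ injects into $E_t(K)$. Hence
$\rank E_t(K)=r$. The image of $E(F)\otimes\Q_\ell/\Z_\ell$ is then all of
$E_t(K)\otimes\Q_\ell/\Z_\ell$, so $\Gamma_t=\Sha(E_t/K)[\ell^\infty]$.
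\end{proof}

\subsection{Necessity of the Tate conjecture}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:annihilator} gives one implication. For the other, suppose
that the Tate conjecture fails. Put $V=V_\ell E$ and
$W=H^1(\PP^1_{\overline K},j_*V)$, where $j$ is the inclusion of $U$. The space
$H^2(\overline X,\Q_\ell(1))$ is the direct sum of $W$ and the span of the zero
section and the fiber components. So $\dim W^{G_K}>r$.

As $V$ has no geometric invariants, $W^{G_K}$ embeds in $H^1(U,V)$. It defines
an extension of lisse sheaves
\[
 0\longrightarrow V\longrightarrow\mathcal V\longrightarrow W^{G_K}
 \longrightarrow0 .
\]
For $t\in U(K)$, the fiber $\mathcal V_t$ is the preimage of $W^{G_K}$ in
$H^1_c(\PP^1_{\overline K}\setminus\{t\},j_*V)$. By the Leray spectral sequence
it is a subquotient of $H^2_c(\overline X\setminus\overline X_t,\Q_\ell(1))$,
and hence is de Rham at the places above $\ell$. At those places the
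specialized classes lie in $H^1_g(K_v,V_t)$, which is the Kummer image
\cite[Example~3.11]{BK}. At the other places $H^1(K_v,V_t)=0$.

For $t$ outside a thin set, $G_K$ and $\pi_1(U)$ have the same image in
$\operatorname{GL}(\mathcal V_t)$ \cite[Sec.~10.6]{Se1}. Specialization is then
injective on $W^{G_K}$, and $\Sel_{\ell^\infty}(E_t/K)$ has corank greater than
$r$. Thus $\mathcal N$ is thin. A thin set is not dense in
$\prod_v\PP^1(K_v)$ \cite[Theorem~3.5.3]{Se2}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unconditional}]
Over number fields the Tate conjecture holds for rational surfaces, for K3
surfaces, and for surfaces geometrically dominated by a product of curves
\cite[Sec.~5]{Ta}. The last class contains the isotrivial elliptic surfaces.
The curves in (2) and (3) are split and have a singular fiber. They satisfy (C)
with $\phi=\sqrt{-3}$ and $\phi=1+i$, whose kernels are generated by
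$[1:-\zeta_3:0]$ and $(0,0)$ respectively.
\end{proof}

\section{Singular fibers of higher degree}\label{sec:schinzel}
The results of this section are conditional on Schinzel's hypothesis (H). We
use the following consequence of it \cite[Lemma~4.1]{CSD}. Let $P_\alpha$ be
finitely many distinct monic irreducible polynomials over $\Q$, and let $S$ be
a sufficiently large finite set of primes. Then there are arbitrarily large
$S$-integers $t$, arbitrarily close to given elements of $\Q_v$ for $v\in S$,
such that each $P_\alpha(t)$ is an $S$-unit times a prime.

\begin{theorem}\label{thm:schinzel}
Assume \textup{(H)}. Let $E/\Q(T)$ have a point of order two and satisfy
\textup{(M)} at closed points $\alpha_\pm$, with singular fibers over points of
any degree. Then $\mathcal N$ is dense in $\prod_v\PP^1(\Q_v)$ if and only if
the Tate conjecture holds for $X$.
\end{theorem}

\begin{proof}
The proof of necessity did not use splitting. For sufficiency, choose $T$ so
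that $\infty$ has good reduction and lies in the prescribed open set of
$\PP^1(\mathbb R)$. We repeat the argument with the affine line in place of
both $\PP^1$ and the punctured plane. Thus $U=\mathbf A^1\setminus\Delta$ and
$\mu=1$, and $t$ is integral outside $S$. The minimal polynomial $P_\alpha(t)$
replaces $l_\alpha(z)$. The neighborhoods at the real place are the intervals
$(c,\infty)$, on which solubility and the invariants in \eqref{eq:lambda} are
constant for large $c$. Hypothesis (H) replaces Kai's theorem.

A large prime dividing $P_\alpha(t)$ exactly once determines a prime of degree
one of $\Q(\alpha)$. We take $k_\alpha$, $\partial_\alpha$, $\sigma_\alpha$,
$\gamma_\alpha$ and the abelian extension of Lemma~\ref{lem:abelian} over
$\Q(\alpha)$, and apply Artin reciprocity to $t-\alpha$ in that field. Primes
of degree one suffice in each use of the Chebotarev theorem.

Three further points change. First, classes in $H$ may now ramify at $\infty$.
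Their ramification lies in $E_\infty[2^\infty](-1)^{G_\Q}$, which is finite by
the Weil bounds, so Lemma~\ref{lem:finite} still holds. Second, the obstruction
in Proposition~\ref{prop:fixed} is constant because
$\Br(\mathbf A^1)=\Br(\Q)$. Third, every product $u\prod P_\alpha^{e_\alpha}$
is now a unit on $U$. We allow all exponents in \eqref{eq:classes}, omit
$\q_\pm$, and put $x_\pm=1$. Then Proposition~\ref{prop:geometric} needs no
condition on $\sum e_\alpha$, and Lemma~\ref{lem:detect} follows from the first
paragraph of its proof. The remaining arguments are unchanged.
\end{proof}

\begin{corollary}
Assume \textup{(H)}. There are infinitely many $j$-invariants of elliptic
curves over $\Q$ with rank exactly nine and finite $2$-primary
Tate--Shafarevich group.
\end{corollary}

\begin{proof}
Elkies \cite{El} constructed a nonisotrivial elliptic K3 surface with
Mordell--Weil group $\Z/2\Z\times\Z^9$ over $\Q(T)$. Write it as
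$y^2=x(x^2+ax+b)$, where $b$ and $a^2-4b$ are binary forms of degree eight. The
degree $n$ of the conductor is the sum of their numbers of distinct zeros, and
the Shioda--Tate formula bounds the rank by $n-6$. A fiber $\mathrm I_m^*$
would be a multiple zero of both forms and would give $n\le14$. So there is no
such fiber, and (M) holds by the proof of Lemma~\ref{lem:cases}. Apply
Theorem~\ref{thm:schinzel}.
\end{proof}

\end{document}
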